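\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\title{Doubling inequalities and optimal lower order terms\\ for powers of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:}
We prove a doubling inequality, and hence strong unique continuation, for the cube of the Laplacian perturbed by an arbitrary fifth order operator with Lipschitz coefficients, in every dimension. We then find the exact regularity required: a modulus of continuity $\omega$ is admissible for the fifth order coefficients if and only if $\int_0^1(s\omega(s))^{-1/2}ds=\infty$. Finally, we determine the admissible order for every power. All smooth perturbations of $\Delta^m$ of order $h<2m$ have strong unique continuation if and only if $h\le(3m+1)/2$ in dimension at least three, and if and only if $h\le(3m+3)/2$ in the plane.

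\section{Introduction}

In this work we study which lower order terms can be added to a power of the Laplace operator without destroying unique continuation. Our starting point is the paper \cite{MRSV} by Morassi, Rosset, Sincich and Vessella on nanoplates. They observed that, in strain gradient elasticity, the deflection of an isotropic plate satisfies
\begin{equation}\label{eq:old}
|\Delta^3u|\le M\Big(|D\Delta^2u|+\sum_{k=0}^4|D^ku|\Big)\quad\mbox{in }B_1\subset\R^2 .
\end{equation}
Their main theorem states that, for a suitable radius $R$ and all $r<R/2^8$, the solutions of \eqref{eq:old} obey the doubling inequality
\begin{equation}\label{eq:olddoub}
\int_{B_{2r}}u^2\le CN_*^{8}\int_{B_r}u^2,\qquad N_*=\int_{B_R}u^2\Big/\int_{B_{R/2^7}}u^2 .
\end{equation}
This result has since been applied to inverse problems in \cite{MRSV2}, \cite{AMRSV}.

An equation has the Weak Unique Continuation Property (WUCP) in a connected open set if no nontrivial solution vanishes on a nonempty open subset. It has the Strong Unique Continuation Property (SUCP) if no nontrivial solution vanishes to infinite order, in the $L^2$ sense, at a point. Doubling inequalities are a quantitative form of the SUCP.

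Consider the operators
\begin{equation}\label{eq:model}
\Delta^m+\sum_{|\alpha|\le h}a_\alpha(x)\partial^\alpha,\qquad h\le 2m-1,\quad x\in\R^n .
\end{equation}
For bounded coefficients and $h\le 3m/2$, the WUCP is due to Protter \cite{Pr}, the SUCP to Lin \cite{Li}, and doubling inequalities to Lin, Nagayasu and Wang \cite{LNW}. See also \cite{CG}, \cite{CK}, \cite{Zhu} and, for critical potentials, \cite{Kw}. Inequality \eqref{eq:old} exceeds this order by the special term $D\Delta^2u$. For general terms of order above $3m/2$, the results known to us concern the Cauchy problem and the WUCP. Cohen \cite{Co} showed that the WUCP can fail for $m=3$, $h=5$, whereas Watanabe \cite{Wa} proved that it holds in this case if the coefficients are Lipschitz. Further results on multiple characteristics are in \cite{Go}, \cite{Su}, \cite{Fu}, and we claim no novelty for the WUCP with Lipschitz coefficients. In the negative direction, the examples of Pli\'s \cite{Pl} lead to nonuniqueness with $C^\infty$ coefficients when $h>(3m+3)/2$.

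We prove the following results.

\smallskip
(a) \emph{Arbitrary fifth order terms} (Theorem \ref{theo:doubling}). Let $n\ge2$, let $L_5$ be any operator of order five with Lipschitz complex coefficients, and let
\begin{equation}\label{eq:new}
|\Delta^3u+L_5u|\le M\Big(|D^3\Delta u|+\sum_{k=0}^4|D^ku|\Big)\quad\mbox{in }B_1\subset\R^n .
\end{equation}
For every $\varepsilon>0$, every sufficiently small $R$ and all $r\le R/4$,
\begin{equation}\label{eq:newdoub}
\int_{B_{2r}}|u|^2\le CN^{1+\varepsilon}\int_{B_r}|u|^2,\qquad N=\int_{B_R}|u|^2\Big/\int_{B_{R/2}}|u|^2 .
\end{equation}
No exponent below $1$ is possible. The principal symbol may be the cube of a Lipschitz Riemannian metric, and the result holds for all powers $m\ge3$ with terms of order $[(3m+1)/2]$.

\smallskip
(b) \emph{The exact regularity} (Theorems \ref{theo:doubling} and \ref{theo:modulus}). Inequality \eqref{eq:new} has the SUCP for all $L_5$ whose coefficients have the concave modulus of continuity $\omega$ if and only if
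\[
\int_0^1\frac{ds}{\sqrt{s\,\omega(s)}}=\infty .
\]
Thus $s\log^2(1/s)$ is admissible, and no higher power of the logarithm is. When the integral converges even the WUCP fails, with real coefficients. We obtain the corresponding criterion for every odd $m$.

\smallskip
(c) \emph{The exact order} (Corollary \ref{cor:class}). All the operators \eqref{eq:model} with $C^\infty$ complex coefficients have the SUCP if and only if
\[
h\le\frac{3m+1}{2}\quad\mbox{when }n\ge3,\qquad\qquad h\le\frac{3m+3}{2}\quad\mbox{when }n=2,
\]
and \eqref{eq:newdoub} holds throughout this range. In particular, in the plane $\Delta^4$ and $\Delta^5$ admit arbitrary smooth lower order terms, and the range of Pli\'s's examples cannot be enlarged.

\smallskip
Terms of these orders cannot be absorbed in a Carleman estimate for $\Delta^m$, so we keep them inside the operator. We use an inequality of the type of Tr\`eves \cite{Tr}, which is uniform in the lower order terms, and we freeze the coefficients on small balls as H\"ormander did in \cite{Ho59}. The weights are convex functions of $\log|x|$, as in \cite{KT}, \cite{MRSV}. As in \cite{LNW}, we pass to power weights at the smallest scales. The extra order in the plane comes from Euler's identity for homogeneous polynomials. It implies that the points where the coefficients cannot be frozen lie very close to algebraic curves, and there we can add convexity to the weight at a negligible cost.

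Section \ref{sec:not} contains notation and assumptions. In Section \ref{sec:doub} we prove the Carleman estimates and deduce the doubling and three spheres inequalities. Section \ref{sec:opt} contains the counterexamples. The covering lemma used in the planar case is proved in the Appendix.

\section{Notation}\label{sec:not}

Throughout, $n\ge2$, $m\ge3$, and $[a]$ is the integer part of $a$. Solutions and coefficients may be complex valued. We write $B_r(y)$ for the open ball with center $y$ and radius $r$, $B_r=B_r(0)$, $\|\cdot\|$ for the $L^2$ norm and $\|U\|_r=\|U\|_{L^2(B_r)}$. The product $\zeta\cdot\eta=\sum\zeta_j\eta_j$ is bilinear on $\CC^n$.

The symbol of $P=\sum a_\alpha(x)\partial^\alpha$ is $P(x,\zeta)=\sum a_\alpha(x)\zeta^\alpha$, and $P^{(\beta)}$ is the operator with symbol $\partial_\zeta^\beta P(x,\zeta)$. Coefficients are measurable and defined at every point. For a polynomial $q$ of one variable we set $|q|_*=\max_{|u|\le1}|q(u)|$, with $u\in\CC$.

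A modulus of continuity is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$, $\omega(1)=1$. We put
\[
\ell(\tau)=\big(\tau\,\omega(1/\tau)\big)^{2/(m+1)} .
\]
Then $\ell(1)=1$ and
\begin{equation}\label{eq:ell}
\ell(\tau)\le\ell(\lambda\tau)\le\lambda^{1/2}\ell(\tau)\qquad\mbox{for }\lambda\ge1,\ \tau>0 .
\end{equation}
The relevant condition on $\omega$ is
\begin{equation}\label{eq:osgood}
\int_1^\infty\frac{d\tau}{\tau\,\ell(\tau)}=\int_0^1\Big(\frac{s}{\omega(s)}\Big)^{\frac2{m+1}}\frac{ds}{s}=\infty .
\end{equation}
We consider two classes of operators in $B_1$.

\medskip
\noindent\textbf{(A)} Here $h=[(3m+1)/2]$, $p(x,\zeta)=g(x)\zeta\cdot\zeta$ with $g$ real, symmetric and positive definite, $g(0)=I$, and
\[
P(x,\zeta)=p(x,\zeta)^m+\sum_{|\alpha|=h}a_\alpha(x)\zeta^\alpha+\sum_{j=0}^{m-1}\ \sum_{|\alpha|\le3(m-j)/2}b_{j\alpha}(x)\,p(x,\zeta)^j\zeta^\alpha .
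\]
We assume that $|a_\alpha|,|b_{j\alpha}|\le M$ and that, for some $\omega$ satisfying \eqref{eq:osgood},
\[
|a_\alpha(x)-a_\alpha(y)|\le M\omega(|x-y|),\qquad |g(x)-g(y)|\le M|x-y|\,\ell(|x-y|^{-1}).
\]
The case of Lipschitz $g$ and $a_\alpha$ is $\omega(s)=s$, $\ell\equiv1$.

\medskip
\noindent\textbf{(B)} Here $n=2$, $m\ge4$, $h=[(3m+3)/2]$, and $P$ is the operator \eqref{eq:model}. We assume that $|a_\alpha|\le M$ for all $\alpha$, and that $\|a_\alpha\|_{C^{40m}(B_1)}\le M$ for $|\alpha|>3m/2$. In this case we set $\ell\equiv1$. The number $40m$ has not been optimized.

\medskip
A function $U\in H^{2m}(B_1)$ such that
\[
\Big|\Delta^mU+\sum_{|\alpha|=h}a_\alpha\partial^\alpha U\Big|\le M\sum_{j=0}^{m-1}\ \sum_{|\alpha|\le3(m-j)/2}|\partial^\alpha\Delta^jU|
\]
solves an equation $PU=0$ of the form (A), with $g=I$ and suitable $b_{j\alpha}$. So (A) includes \eqref{eq:old} and \eqref{eq:new}. In both classes $|g(x)-I|\le M|x|^{1/2}$, where $g=I$ in case (B). Hence
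\begin{equation}\label{eq:pert}
|(P-\Delta^m)v|\le C|x|^{1/2}|D^{2m}v|+C\sum_{j<2m}|D^jv| .
\end{equation}
We fix
\[
\gamma=\frac1{20m},\qquad \delta=\frac1{1000m^3}.
\]
Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n,m,M$. We work in balls $B_{2R}$ with $R\le R_1$, where $R_1$ is small. In Section \ref{sec:doub}, $o(1)$ denotes a quantity which tends to zero with $R_1$, uniformly for fixed $n,m,M$.

\section{Doubling and three spheres inequalities}\label{sec:doub}

\subsection{Carleman estimates}

We begin with a general criterion. It applies when, on a suitable scale, the full symbol is close to a polynomial in a single complex linear form.

\begin{prop}[\textbf{Carleman estimate by freezing}]\label{prop:gen}
There are $K\ge1$, $\mu_0\in(0,\frac12)$ and $C$, depending only on $n$ and $m$, with the following property. Let $P$ be an elliptic operator of order $2m$ with bounded coefficients in an open set $\Omega$. Let $\varphi\in C^2(\Omega)$ be real, let $\kappa\in C(\Omega)$ be positive, and let $\cA\subset\Omega$. Set
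\[
B(y)=B_{K/\kappa(y)}(y),\qquad\Gamma(y)=1+|D^2\varphi(y)|/\kappa(y)^2 .
\]
Assume that for every $y\in\cA$ we have $B(y)\subset\Omega$ and:
\begin{itemize}
\item[(i)] in $B(y)$, $\kappa(y)/2\le\kappa\le2\kappa(y)$, and $\varphi$ differs by at most $1$ from its second order Taylor polynomial at $y$;
\item[(ii)] for every $\zeta\in\CC^n$ with $\operatorname{Re}\zeta=-\nabla\varphi(y)$ there are a unit vector $\nu\in\CC^n$ and a polynomial $q$ of degree at most $2m$ such that $D^2\varphi(y)\nu\cdot\bar\nu\ge\kappa(y)^2$ and
\begin{equation}\label{eq:H}
|P(x,\zeta+\kappa(y)\eta)-q(\nu\cdot\eta)|\le\mu_0\Gamma(y)^{-4m}|q|_*
\end{equation}
for all $x\in B(y)$ and $\eta\in\CC^n$, $|\eta|\le1$.
\end{itemize}
Then, for every $v\in H^{2m}$ with compact support in $\cA$,
\begin{equation}\label{eq:gen}
\sum_\beta\|\kappa^{|\beta|-2m}e^\varphi P^{(\beta)}v\|\le C\|\kappa^{-2m}e^\varphi Pv\| .
\end{equation}
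\end{prop}

\begin{proof}
In this proof $C$ depends only on $n$ and $m$, and not on $K$ or $\mu_0$.

\emph{Step 1: localization in frequency.} Suppose first that $v$ is supported in one ball $B(y)$. The statement is invariant under translations and dilations, so let $y=0$, $\kappa(0)=1$. Conjugating $P$ by the exponential of the affine part of $\varphi$ and using (i), we may assume that $\varphi$ is the quadratic form $\frac12D^2\varphi(0)x\cdot x$ on $\R^n$. Then (ii) holds for $\zeta=i\xi$, $\xi\in\R^n$. Write $\|f\|_\varphi=\|e^\varphi f\|$, $\Gamma=\Gamma(0)$, $\mu=\mu_0\Gamma^{-4m}$ and $P_0=P(0,\cdot)$. For a polynomial $Q$ let $\widetilde Q(\xi)=\sum_\beta|Q^{(\beta)}(i\xi)|$.

Choose $\vartheta\in C_0^\infty(B_{1/(K\Gamma)})$ with $\|\vartheta\|=1$ and $\|\partial^\alpha\vartheta\|\le C(K\Gamma)^{|\alpha|}$ for $|\alpha|\le4m$. For $f\in L^2$ supported in $B_K$ put $f_\xi=(e^{i\xi\cdot x}\vartheta)*f\in C_0^\infty$. Plancherel's formula gives
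\begin{equation}\label{eq:planch}
\int\|(\partial-i\xi)^\alpha f_\xi\|_\varphi^2\,d\xi=(2\pi)^n\iint e^{2\varphi(x+x')}|\partial^\alpha\vartheta(x')|^2|f(x)|^2\,dx\,dx' .
\end{equation}
On the support of the integrand $|\varphi(x+x')-\varphi(x)|\le2$. So \eqref{eq:planch} is comparable to $\|\partial^\alpha\vartheta\|^2\|f\|_\varphi^2$. Define
\[
S=\sum_\beta\|P_0^{(\beta)}(\partial)v\|_\varphi,\qquad
J^2=\sum_{|\alpha|\le2m}\int\widetilde P_0(\xi)^2\|(\partial-i\xi)^\alpha v_\xi\|_\varphi^2\,d\xi .
\]
By Taylor's formula, $P_0^{(\beta)}(i\xi)=\sum_\alpha\frac1{\alpha!}(i\xi-\partial)^\alpha P_0^{(\alpha+\beta)}(\partial)$. Therefore \eqref{eq:planch} yields
\begin{equation}\label{eq:J}
J\le C(K\Gamma)^{4m}S .
\end{equation}

\emph{Step 2: the frozen operator.} Fix $\xi$, take $\nu,q$ from (ii), and let $Z=\nu\cdot(\partial-i\xi)$. For $a\in\CC$, the operator $T=e^\varphi(Z-a)e^{-\varphi}$ satisfies $T^*T-TT^*=2D^2\varphi\,\nu\cdot\bar\nu\ge2$. Hence $\|f\|_\varphi\le\|(Z-a)f\|_\varphi$ for $f\in C_0^\infty$. Since $q'(u)$ is the sum of $q(u)/(u-a)$ over the roots $a$ of $q$, we get $\|q'(Z)f\|_\varphi\le2m\|q(Z)f\|_\varphi$. By iteration,
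\begin{equation}\label{eq:treves}
\sum_j\|q^{(j)}(Z)f\|_\varphi\le C\|q(Z)f\|_\varphi .
\end{equation}
By \eqref{eq:H}, $|q|_*\le C\widetilde P_0(\xi)$, and the coefficients of the polynomial $\eta\mapsto P_0(i\xi+\eta)-q(\nu\cdot\eta)$ are bounded by $C\mu\widetilde P_0(\xi)$. So \eqref{eq:treves} implies
\[
\sum_\beta\|P_0^{(\beta)}(\partial)v_\xi\|_\varphi\le C\|P_0(\partial)v_\xi\|_\varphi+C\mu\widetilde P_0(\xi)\sum_{|\alpha|\le2m}\|(\partial-i\xi)^\alpha v_\xi\|_\varphi .
\]
Squaring and integrating in $\xi$ we obtain
\begin{equation}\label{eq:frozen}
S\le C\|P_0(\partial)v\|_\varphi+C\mu J .
\end{equation}

\emph{Step 3: variable coefficients.} Consider the polynomials $Q$ of degree at most $2m$ for which the norm $\sup_\xi\widetilde Q/\widetilde P_0$ is finite. They form a normed space of bounded dimension. By Auerbach's lemma it has a basis of unit vectors $Q_j$ whose coordinate functionals have norm one. By \eqref{eq:H}, $P(x,\cdot)-P_0$ has norm at most $C\mu$ for $x\in B_K$. So it equals $\sum c_j(x)Q_j$ with $|c_j|\le C\mu$. Expanding $Q_j^{(\beta)}$ at $i\xi$ and using \eqref{eq:planch}, we find $\|Q_j^{(\beta)}(\partial)v\|_\varphi\le CJ$. Hence
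\[
\sum_\beta\|P^{(\beta)}v-P_0^{(\beta)}(\partial)v\|_\varphi\le C\mu J .
\]
By \eqref{eq:J}, $\mu J\le C\mu_0K^{4m}S$. If $\mu_0K^{4m}$ is small enough, the error terms can be absorbed in \eqref{eq:frozen}. In the original variables this gives
\begin{equation}\label{eq:local}
\sum_\beta\kappa(y)^{|\beta|}\|e^\varphi P^{(\beta)}v\|\le C\|e^\varphi Pv\|\qquad\mbox{if }\operatorname{supp}v\subset B(y).
\end{equation}

\emph{Step 4: summation.} For general $v$, choose a maximal family of points $y_j\in\operatorname{supp}v$ for which the concentric balls $\frac1{10}B(y_j)$ are disjoint. By (i), the radii of two intersecting balls $B(y)$ have ratio at most $4$. So the balls $\frac12B(y_j)$ cover $\operatorname{supp}v$, and the $B(y_j)$ have bounded overlap. Take $\chi_j\in C_0^\infty(B(y_j))$ equal to $1$ on $\frac12B(y_j)$, with $|\partial^\beta\chi_j|\le C(\kappa(y_j)/K)^{|\beta|}$. Apply \eqref{eq:local} to $\chi_jv$, multiply by $\kappa(y_j)^{-2m}$, square and sum. Since $P(\chi_jv)=\sum\frac1{\beta!}\partial^\beta\chi_jP^{(\beta)}v$, the left hand side $\Sigma$ of \eqref{eq:gen} satisfies
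\[
\Sigma\le C\|\kappa^{-2m}e^\varphi Pv\|+CK^{-1}\Sigma .
\]
We choose first $K$ large and then $\mu_0$ small.
\end{proof}

We now define the radial weight. Given $R\le R_1$ and $\tau\ge1$, let $\phi$ solve
\begin{equation}\label{eq:ode}
\phi''=e^{-\delta t}\phi'\,\ell(\phi')\quad\mbox{for }t\ge t_0=-\log(2R),\qquad\phi(t_0)=0,\quad\phi'(t_0)=\tau .
\end{equation}
Separation of variables gives
\begin{equation}\label{eq:slope}
\int_\tau^{\phi'(t)}\frac{d\lambda}{\lambda\,\ell(\lambda)}\le\frac{(2R)^\delta}{\delta}.
\end{equation}
By \eqref{eq:osgood}, $\phi$ exists for all $t\ge t_0$ and $\phi'$ is bounded. We put $\Phi(x)=\phi(-\log|x|)$, $\tau_r=\phi'(-\log r)$, and
\[
r_1=\max\{r\in(0,R]:\ r\le\tau_r^{-5m}\},\qquad \cA=\{r_1<|x|<R\}.
\]
The annulus $\cA$ may be empty.

\begin{prop}[\textbf{Carleman estimate in case (A)}]\label{prop:A}
Let $P$ satisfy (A). If $R_1$ is small enough, then for every $\tau\ge1$ and every $v\in H^{2m}$ with compact support in $\cA$,
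\[
\|e^\Phi v\|\le C\big\||x|^{2m}e^\Phi Pv\big\| .
\]
\end{prop}

\begin{proof}
We check the assumptions of Proposition \ref{prop:gen} with $\varphi=\Phi$ and $\kappa(x)^2=\phi''(-\log|x|)/(4|x|^2)$. Fix $y\in\cA$, and let $r=|y|$, $\lambda=\tau_r$, so that $\lambda^{-1}\le r^{1/(5m)}$. We dilate the variables by $1/r$ and multiply $P$ by $r^{2m}$. Then $|y|=1$, and the new coefficients $a_\alpha$, $b_{j\alpha}$ are $O(r)$. Writing $\kappa=\kappa(y)$, we have $4\kappa^2=r^\delta\lambda\ell(\lambda)$. Hence
\begin{equation}\label{eq:kappa}
\lambda^{0.99}\le r^\delta\lambda\le4\kappa^2\le\lambda^{3/2},\qquad\kappa/\lambda\le r^\gamma .
\end{equation}

As long as $|t+\log r|\le1$ and $\lambda/2\le\phi'(t)\le2\lambda$, we have $\phi''(t)\le C\kappa^2$. By continuity, $\phi'=\lambda+O(\kappa)=\lambda(1+o(1))$ on $B(y)$, and so $\kappa(x)=\kappa(1+o(1))$ there. By \eqref{eq:ell}, $\phi''$ is locally Lipschitz and $|\phi'''|\le\phi''(1+2\phi''/\phi')$. Thus $|D^3\Phi|\le C(\lambda+\kappa^2+\kappa^4/\lambda)=o(\kappa^3)$ on $B(y)$, and (i) holds.

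We have $\nabla\Phi(y)=-\lambda y$ and, for unit $\nu\in\CC^n$,
\begin{equation}\label{eq:hess}
D^2\Phi(y)\nu\cdot\bar\nu=4\kappa^2|\nu\cdot y|^2+\lambda(2|\nu\cdot y|^2-1).
\end{equation}
In particular $\Gamma(y)\le Cr^{-\delta}$. It is therefore enough to bound the left hand side of \eqref{eq:H} by $Cr^{5m\delta}|q|_*$. For $x\in B(y)$, the assumptions (A) and \eqref{eq:ell} give
\begin{align}
|g(x)-g(y)|&\le Cr^{1/2}\ell(\lambda)/\kappa\le Cr^{1/2-\delta}\kappa/\lambda,\label{eq:oscg}\\
|a_\alpha(x)-a_\alpha(y)|&\le Cr\,\omega(1/\kappa)\le Cr\,\ell(\lambda)^{\frac{m+1}2}/\kappa\le Cr^{1-m\delta}\kappa^m\lambda^{-\frac{m+1}2}.\label{eq:osca}
\end{align}
Let $\zeta=\lambda y+i\xi$ and $|\eta|\le1$.

Suppose first that $|p(y,\zeta)|>r^{2\delta}|\zeta|^2$. We take $\nu=y$ and the constant $q=p(y,\zeta)^m$. Since $|\zeta|\ge\lambda$, we have $|P(x,\zeta+\kappa\eta)-q|\le Cr^\gamma|\zeta|^{2m}\le Cr^{\gamma-2m\delta}|q|$, which is sufficient.

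Suppose now that $|p(y,\zeta)|\le r^{2\delta}|\zeta|^2$. Since $g(y)=I+O(r^{1/2})$ and $|\zeta|^2=2\lambda^2-\operatorname{Re}\,\zeta\cdot\zeta$, we get $|\zeta|^2=2\lambda^2(1+O(r^{2\delta}))$. The vector $\nu=g(y)\zeta/|g(y)\zeta|$ thus satisfies $|\nu\cdot y|^2\ge\frac12-Cr^{2\delta}$. By \eqref{eq:kappa}, the quantity \eqref{eq:hess} is at least $\kappa^2$. Let $L(x,\zeta)=\sum_{|\alpha|=h}a_\alpha(x)\zeta^\alpha$ and
\[
\pi(u)=p(y,\zeta)+2\kappa|g(y)\zeta|\,u,\qquad q(u)=\pi(u)^m+L(y,\zeta),\qquad Y=|p(y,\zeta)|+\kappa\lambda .
\]
The coefficients of $u$ and $u^m$ in $q$ show that
\[
|q|_*\ge c\,\kappa\lambda\,Y^{m-1}\ge c(\kappa\lambda)^m,
\]
whatever the size of $L(y,\zeta)$. By \eqref{eq:kappa} and \eqref{eq:oscg}, $p(x,\zeta+\kappa\eta)=\pi(\nu\cdot\eta)+O(r^\gamma\kappa\lambda)$. Hence
\[
|p(x,\zeta+\kappa\eta)^m-\pi(\nu\cdot\eta)^m|\le Cr^\gamma|q|_* .
\]
By \eqref{eq:osca} and $h\le(3m+1)/2$,
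\[
|L(x,\zeta+\kappa\eta)-L(y,\zeta)|\le Cr^{1-m\delta}(\kappa\lambda)^m+Cr\kappa\lambda^{\frac{3m-1}2}\le Cr^{1-m\delta}|q|_* .
\]
Finally, the term with coefficient $b_{j\alpha}$ is bounded by
\[
CrY^j\lambda^{3(m-j)/2}\le Cr^{1-m\delta}Y^j(\kappa\lambda)^{m-j}\le Cr^{1-m\delta}|q|_* .
\]
This proves (ii). In the original variables $\kappa(x)\ge1/|x|$ on $\cA$, so the terms with $|\beta|=2m$ in \eqref{eq:gen} give the assertion.
\end{proof}

At the smallest scales all the lower order terms can be absorbed.

\begin{prop}[\textbf{Carleman estimate with power weights}]\label{prop:power}
Let $P$ satisfy (A) or (B). If $\tau-\frac{n+1}2$ is a positive integer and $\rho\le c\tau^{-2m}$, then for every $v\in H^{2m}$ with compact support in $B_\rho\setminus\{0\}$,
\[
\big\||x|^{-\tau}v\big\|\le C\big\||x|^{2m-\tau}Pv\big\| .
\]
\end{prop}

\begin{proof}
By \cite[Lemma 2.1]{Li} (see \cite[(3.1)]{LNW}), for such $\tau$ and $v$,
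\[
\sum_{j=0}^{2m}\tau^{m-j}\big\||x|^{j-\tau}D^jv\big\|\le C\big\||x|^{2m-\tau}\Delta^mv\big\| .
\]
By \eqref{eq:pert}, $\||x|^{2m-\tau}(P-\Delta^m)v\|$ is at most $C\rho^{1/2}\tau^m$ times the left hand side.
\end{proof}

\subsection{A Carleman estimate in the plane}\label{sec:plane}

\begin{prop}[\textbf{Carleman estimate in case (B)}]\label{prop:B}
Let $P$ satisfy (B). If $R_1$ is small enough, then for every $\tau\ge1$ and every $v\in H^{2m}$ with compact support in $\cA$,
\[
\|e^\Phi v\|\le C\exp(2\tau^{1-2\gamma})\big\||x|^{2m}e^\Phi Pv\big\| .
\]
\end{prop}

The proof rests on two lemmas. We may assume that $\cA\ne\emptyset$. Since $\ell\equiv1$, \eqref{eq:slope} gives $\tau\le\phi'\le2\tau$. Put $s=\tau^{-\gamma}$. For $r_1<r<R$ we have
\begin{equation}\label{eq:sr}
\tau^{-1}\le2r^{1/(5m)},\qquad s\le Cr^{10m\delta}.
\end{equation}
In particular $\tau$ is large. Cover $\cA$ by finitely many discs $\cD=B_{s|y_\cD|}(y_\cD)$, $y_\cD\in\cA$, in such a way that the concentric discs $4\cD$ have bounded overlap.

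When working on one of these discs, we put $r=|y_\cD|$, dilate the variables by $1/r$ and multiply $P$ by $r^{2m}$. Then $\cD$ has radius $s$, and the bound $M$ on the coefficients is replaced by $Cr$. For integers $k\ge0$ let
\[
\kappa_k=2^{k-2}(r^\delta\tau)^{1/2}.
\]
We have $\tau^{0.49}\le\kappa_0\le\tau^{1/2}$. On $4\cD$, using the operator norm for the Hessian,
\begin{equation}\label{eq:Phi}
\Delta\Phi=\phi''/|x|^2\ge8\kappa_0^2,\qquad|D^2\Phi|\le4\tau,\qquad|D^3\Phi|\le C\tau .
\end{equation}

Let $\nu$ be one of the two vectors $(1,\pm i)/\sqrt2$. We use the coordinates $z=\nu\cdot\zeta$, $w=\bar\nu\cdot\zeta$, in which $\zeta\cdot\zeta=2zw$ and $|\zeta|^2=|z|^2+|w|^2$. In the symbol of $P$ we drop the terms of order at most $3m/2$, and replace the other coefficients by their Taylor polynomials of degree $40m-1$ at $y_\cD$. We obtain a polynomial in all the variables,
\[
\Pi(x,z,w)=(2zw)^m+\sum_{i+j\le h}c_{ij}(x)z^iw^j,\qquad|c_{ij}|+|\nabla c_{ij}|\le Cr\ \mbox{ on }2\cD .
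\]
Since $s^{40m}=\tau^{-2}$,
\begin{equation}\label{eq:PPi}
|P-\Pi|\le Cr\tau^{3m/2}\qquad\mbox{for }x\in2\cD,\ |\zeta|\le4\tau .
\end{equation}
Finally, we set
\[
W=\{(z,w):\ |z|\le2s^4\tau,\ |w+2\bar\nu\cdot\nabla\Phi(y_\cD)|\le20s\tau\},\qquad
\widetilde\Pi_k=\sum_{j\ge0}\kappa_k^j|\partial_z^j\Pi| .
\]
On $W$ we have $\tau\le|w|\le3\tau$. The first lemma says that $\Pi$ depends weakly on $w$.

\begin{lem}\label{lem:euler}
On $2\cD\times W$ we have $\widetilde\Pi_k\ge c(\kappa_k\tau)^m$. If $\kappa_k\le s^4\tau$, then also
\begin{equation}\label{eq:dw}
\kappa_k|\partial_w\Pi|\le C(s^4+r^{1/3}2^{-k})\,\widetilde\Pi_k .
\end{equation}
\end{lem}

\begin{proof}
For $j\le m$,
\begin{equation}\label{eq:dz}
\partial_z^j\Pi=\frac{2^mm!}{(m-j)!}\,z^{m-j}w^m+O(r\tau^{h-j}).
\end{equation}
The case $j=m$ gives the first assertion. Let $d=2h-3m$, so that $d\in\{2,3\}$ and $m\ge d+2$. Write $\kappa=\kappa_k$ and
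\[
\varrho=\frac\kappa\tau,\qquad X=\frac{|z|}\kappa,\qquad Y=\frac{\widetilde\Pi_k}{(\kappa\tau)^m}\ge c,\qquad b=r\Big(\frac\tau{\kappa^2}\Big)^{\frac{m-d}2}.
\]
Then $\varrho+\varrho X\le3s^4$ and $b+b\tau/\kappa^2\le Cr^{2/3}4^{-k}$. Euler's identity for the part of degree $h$ gives
\[
w\,\partial_w\Pi=h\Pi-z\,\partial_z\Pi+(2m-h)(2zw)^m+O(r\tau^{h-1}).
\]
Therefore
\[
\frac{\kappa|\partial_w\Pi|}{(\kappa\tau)^m}\le C\big(\varrho Y+\varrho XY+\varrho X^m+b\varrho^{1-d}/\tau\big).
\]
Since $d\le3$, we have $b\varrho^{1-d}/\tau\le b\tau/\kappa^2$. It remains to show that $\varrho X^m\le C(s^4+b^{1/2})Y$.

By \eqref{eq:dz}, $X^{m-j}\le C_0(Y+b\varrho^{j-d})$ for $1\le j\le d$. In particular $X^{m-d}\le C_1Y$ for some $C_1\ge2C_0$. Let $j$ be the least positive integer such that $X^{m-j}\le C_1Y$. If $j=1$, then $\varrho X^m\le C_1\varrho XY\le Cs^4Y$. If $j\ge2$, minimality gives $X\ge c$ and $X^{m-j+1}\le2C_0b\varrho^{j-1-d}$. In each of the cases $(d,j)=(2,2),(3,2),(3,3)$ we have $m-j+1\ge j(d-j+1)$. Hence $(\varrho X^j)^{d-j+1}\le Cb$. As $d-j+1\le2$, it follows that $\varrho X^j\le Cb^{1/2}$ and $\varrho X^m\le Cb^{1/2}Y$.
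\end{proof}

Let $E_k$ be the set of those $x\in2\cD$ such that, for one of the two choices of $\nu$, some $j\in\{1,2\}$ and some $(z,w)\in W$,
\begin{equation}\label{eq:bad}
|\partial_{x_j}\Pi(x,z,w)|\ge r^{5m\delta}\kappa_k\,\widetilde\Pi_k(x,z,w).
\end{equation}
These are the points where freezing at the scale $1/\kappa_k$ may fail. The next lemma is proved in the Appendix.

\begin{lem}\label{lem:cover}
If $\kappa_k>\tau^{3/4}$, then $E_k=\emptyset$. If $\kappa_k\le\tau^{3/4}$, let $\rho_k=r^\delta s\,2^{-(2+\gamma)k}$. There is a finite set $Z_k\subset2\cD$ such that the discs $B_{\rho_k}(y)$, $y\in Z_k$, cover $E_k$, and
\begin{equation}\label{eq:count}
\#(Z_k\cap B_\rho(x))\le C\rho/\rho_k\qquad\mbox{for all }x\in\R^2,\ \rho\ge\rho_k .
\end{equation}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:B}]
\emph{Step 1: correction of the weight.} Let $\beta=\gamma/4$. For $\kappa_k\le\tau^{3/4}$ and $y\in Z_k$ define
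\[
F_{k,y}(x)=100\beta^{-2}\kappa_k^2\rho_k^{2-\beta}\,d_{k,y}(x)^\beta,\qquad d_{k,y}(x)=(\rho_k^2+|x-y|^2)^{1/2}.
\]
Omitting the indices, we have $\Delta d^\beta\ge\beta^2d^{\beta-2}$ and $|D^jd^\beta|\le Cd^{\beta-j}$ for $j\le3$. In particular $\Delta F\ge(\kappa_k\rho_k/d)^2$. Also $2^k\le\tau^{0.26}$, so that $\kappa_k\rho_k=r^\delta s\kappa_02^{-(1+\gamma)k}\ge\tau^{1/10}$. It follows that
\begin{equation}\label{eq:F}
|D^2F|\le C\Delta F,\qquad|D^3F|\le C\tau^{-1/10}(\Delta F)^{3/2},\qquad\Delta F\ge50\kappa_k^2\ \mbox{ in }B_{\rho_k}(y).
\end{equation}
Let $G_\cD=\sum_k\sum_{y\in Z_k}F_{k,y}$. By \eqref{eq:count} and a dyadic decomposition, on $4\cD$ we have
\[
\#Z_k\le Cs/\rho_k,\qquad\sum_{y\in Z_k}d_{k,y}^{\beta-1}\le Cs^\beta/\rho_k,\qquad\sum_{y\in Z_k}d_{k,y}^{\beta-2}\le C\rho_k^{\beta-2}.
\]
The last bound gives $0\le\Delta G_\cD\le C\tau^{3/2}$. Since $(2+\gamma)(1-\beta)>2$, the first two give
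\begin{equation}\label{eq:G}
|D^jG_\cD|\le Cs^{2-j}\sum_k\kappa_k^2(\rho_k/s)^{1-\beta}=o(\kappa_0^2s^{2-j})
\end{equation}
on $4\cD$ for $j\le1$, and on $4\cD\setminus3\cD$ for $j\le3$.

Take $\chi_\cD\in C_0^\infty(4\cD)$ equal to $1$ on $3\cD$, with $|D^j\chi_\cD|\le Cs^{-j}$ for $j\le3$. We bring each $\chi_\cD G_\cD$ back to the original variables and set
\[
\psi=\sum_\cD\chi_\cD G_\cD,\qquad\varphi=\Phi+\psi,\qquad\kappa^2=\tfrac12\Delta\varphi .
\]
Let $H(x)\ge0$ be the sum of $\Delta G_{\cD'}(x)$ over the discs with $x\in3\cD'$. Overlapping discs have comparable values of $r$. Thus, in the dilated variables of a disc $\cD$, \eqref{eq:Phi}, \eqref{eq:F} and \eqref{eq:G} give on $4\cD$
\begin{gather}
|\psi|\le s^2\tau,\qquad|\nabla\psi|\le s\tau,\qquad\kappa_0^2+H/2\le\kappa^2\le C\tau^{3/2},\label{eq:psi}\\
|D^2\varphi|\le C(\tau+H)\le Cr^{-\delta}\kappa^2,\qquad|D^3\varphi|\le C\tau/s+C\tau^{-1/10}H^{3/2}=o(\kappa^3).\nonumber
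\end{gather}
Moreover,
\begin{equation}\label{eq:onE}
\kappa\ge5\kappa_k\quad\mbox{on }E_k .
\end{equation}
For $y\in\cD$ we have $B(y)\subset2\cD$. The bound on $D^3\varphi$ implies $|\nabla(1/\kappa)|=o(1)$, and condition (i) of Proposition \ref{prop:gen} follows.

\emph{Step 2: condition (ii).} Fix $y\in\cD$ and write $\kappa=\kappa(y)$. Both vectors $\nu$ satisfy $D^2\varphi(y)\nu\cdot\bar\nu=\frac12\Delta\varphi(y)=\kappa^2$. Since $\Gamma(y)\le Cr^{-\delta}$, it is again enough to bound the left hand side of \eqref{eq:H} by $Cr^{5m\delta}|q|_*$. If $\operatorname{Re}\zeta=-\nabla\varphi(y)$, then $|\zeta|\ge\tau/2$ and
\begin{equation}\label{eq:zw}
\bar z+w=-2\bar\nu\cdot\nabla\varphi(y).
\end{equation}

Suppose first that $|z|,|w|\ge s^4\tau$. By \eqref{eq:zw}, $|z|$ and $|w|$ differ by $O(\tau)$, so $|zw|\ge cs^4|\zeta|^2$. With the constant $q=(2zw)^m$ we get
\[
|P(x,\zeta+\kappa\eta)-q|\le C\tau^{-1/4}|\zeta|^{2m}\le C\tau^{-1/20}|q| ,
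\]
which is sufficient by \eqref{eq:sr}.

Otherwise, we choose $\nu$ so that $|z|<s^4\tau$. By \eqref{eq:Phi}, \eqref{eq:psi} and \eqref{eq:zw}, we have $(z+\kappa u,w')\in W$ whenever $|u|\le1$ and $|w'-w|\le\kappa$. Let $k\ge0$ be such that $\kappa_k\le\kappa<2\kappa_k$. By (i) and \eqref{eq:onE}, the ball $B(y)$ does not meet $E_k$. For $x\in B(y)$ and $|w'-w|\le\kappa$ consider the polynomial
\[
q_{x,w'}(u)=\Pi(x,z+\kappa u,w').
\]
For $|u|\le1$ we have $\widetilde\Pi_k(x,z+\kappa u,w')\le C|q_{x,w'}|_*$. Hence the definition of $E_k$, together with \eqref{eq:dw} and \eqref{eq:sr}, gives
\[
\kappa^{-1}|\nabla_xq_{x,w'}|_*+\kappa|\partial_{w'}q_{x,w'}|_*\le Cr^{5m\delta}|q_{x,w'}|_* .
\]
Let $q=q_{y,w}$. Gronwall's lemma on the segment from $(y,w)$ to $(x,w')$ yields $|q_{x,w'}-q|_*\le Cr^{5m\delta}|q|_*$. We use this with $w'=w+\kappa\bar\nu\cdot\eta$ and $u=\nu\cdot\eta$. By Lemma \ref{lem:euler}, the error \eqref{eq:PPi} is at most $Cr^{1-m\delta}(\kappa\tau)^m\le Cr^{1-m\delta}|q|_*$. This proves (ii).

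Proposition \ref{prop:gen} now gives $\|e^\varphi v\|\le C\||x|^{2m}e^\varphi Pv\|$, and $|\varphi-\Phi|\le\tau^{1-2\gamma}$.
\end{proof}

\subsection{Doubling and three spheres inequalities}

\begin{lem}[\textbf{Caccioppoli-type inequality}]\label{lem:cacc}
Let $P$ satisfy (A) or (B), and let $U\in H^{2m}(B_1)$ solve $PU=0$. If $R_1$ is small enough, then for $\rho\le R_1$ and $0<a<1$,
\[
\sum_{j=0}^{2m}\rho^j\|D^jU\|_{a\rho}\le C(1-a)^{-2m}\|U\|_\rho .
\]
\end{lem}

\begin{proof}
Let $d(x)=\rho-|x|$. The interior estimate for $\Delta^m$ \cite[Theorem 17.1.3]{Ho} gives
$\sum_{j\le2m}\|d^jD^jU\|_\rho\le C(\|d^{2m}\Delta^mU\|_\rho+\|U\|_\rho)$.
By \eqref{eq:pert}, $\|d^{2m}\Delta^mU\|_\rho$ is at most $C\rho^{1/2}$ times the left hand side.
\end{proof}

\begin{theo}[\textbf{Doubling inequality}]\label{theo:doubling}
Let $P$ satisfy (A) or (B), and let $\varepsilon>0$. There is $R_1>0$, depending only on $n,m,M,\varepsilon$, with the following property. Let $R\le R_1$, let $U\in H^{2m}(B_1)$ be a solution of $PU=0$ which is not identically zero in $B_{R/2}$, and let
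\[
N=\int_{B_R}|U|^2\Big/\int_{B_{R/2}}|U|^2 .
\]
Then
\begin{equation}\label{eq:doubling}
\int_{B_{2r}}|U|^2\le\mathcal K\int_{B_r}|U|^2\qquad\mbox{for every }r\le R/4,
\end{equation}
where $\mathcal K$ depends only on $n,m,M,\varepsilon,\omega$ and $N$. In case (A) with $\omega(s)=s$, and in case (B), one can take
\[
\mathcal K=CN^{1+\varepsilon},
\]
with $C$ depending only on $n,m,M,\varepsilon$.
\end{theo}

We shall use the next lemma twice, with two different weights.

\begin{lem}\label{lem:cut}
Let $0<\theta\le\frac1{10}$ and $0\le\rho_0<\rho\le R_1$. Let $\Psi$ be a positive $C^1$ function on $(\rho_0,\rho)$ with $0\le\tau\le-r\Psi'(r)/\Psi(r)\le T$. Assume that, for some $A\ge1$,
\[
\|\Psi(|x|)v\|\le A\big\||x|^{2m}\Psi(|x|)Pv\big\|
\]
for all $v\in H^{2m}$ with compact support in $\{\rho_0<|x|<\rho\}$. There is $C_\theta$, depending only on $n,m,M,\theta$, such that if $PU=0$ and
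\begin{equation}\label{eq:start}
C_\theta A\,2^{-(1-\theta)\tau}\|U\|_\rho\le\|U\|_{\rho/2},
\end{equation}
then $\|U\|_{2r}\le C_\theta A\,2^{(1+\theta)T}\|U\|_r$ for all $r>0$ with $2\rho_0\le r\le\rho/4$.
\end{lem}

\begin{proof}
Apply the estimate to $\chi U$, where $\chi$ is a cutoff function equal to $1$ for $2^{-\theta/2}r\le|x|\le2^{-\theta}\rho$ and supported in $\{2^{-\theta}r\le|x|\le2^{-\theta/2}\rho\}$. Since $\Psi$ is nonincreasing, Lemma \ref{lem:cacc} gives, for $r\le r'\le\rho/2$,
\[
\Psi(r')\|U\|_{r'}\le\Psi(r)\|U\|_r+\|\Psi\chi U\|\le\tfrac12C_\theta A\,\Psi(2^{-\theta}r)\|U\|_r+\tfrac12C_\theta A\,\Psi(2^{-\theta}\rho)\|U\|_\rho .
\]
We have $\Psi(2^{-\theta}\rho)\le2^{-(1-\theta)\tau}\Psi(\rho/2)$. By \eqref{eq:start}, the last term is at most $\frac12\Psi(\rho/2)\|U\|_{\rho/2}$. The choice $r'=\rho/2$ then shows that it does not exceed the preceding term. We conclude by choosing $r'=2r$ and using $\Psi(2^{-\theta}r)\le2^{(1+\theta)T}\Psi(2r)$.
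\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:doubling}]
Fix $\theta\in(0,\frac1{10}]$ with $(1+7\theta)e^\theta/(1-2\theta)\le1+\varepsilon$. Let $R_1$ be so small that the previous results apply and $(2R_1)^\delta/\delta\le\theta$. Constants may now depend on $\theta$.

We first claim that, for $\lambda\ge C$ and $\rho\le\min\{R,16\lambda^{-5m}\}$,
\begin{equation}\label{eq:inner}
\|U\|_\rho\le2^{(1+3\theta)\lambda}\|U\|_{\rho/2}\quad\Longrightarrow\quad\|U\|_{2r}\le2^{(1+7\theta)\lambda}\|U\|_r\ \mbox{ for all }r\le\rho/4 .
\end{equation}
Indeed, Proposition \ref{prop:power} applies in $B_\rho$ with some parameter $\tau'\in[(1+5\theta)\lambda,(1+5\theta)\lambda+1]$. We use Lemma \ref{lem:cut} with $\Psi(r)=r^{-\tau'}$ and $\rho_0=0$. The claim follows because $(1-\theta)(1+5\theta)>1+3\theta$ and $(1+\theta)(1+5\theta)<1+7\theta$.

Now let $C_1$ be large and define $\tau$ and $T$ by
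\[
\tau=\frac{\frac12\log_2N+C_1}{1-2\theta},\qquad\int_\tau^T\frac{d\lambda}{\lambda\,\ell(\lambda)}=\theta .
\]
The number $T$ is finite by \eqref{eq:osgood}. The weight \eqref{eq:ode} satisfies $\tau\le\phi'\le T$ by \eqref{eq:slope}.

If $r_1\ge R/16$, then $R\le16\tau^{-5m}$, and \eqref{eq:inner} applies with $\rho=R$ and $\lambda=\tau$.

If $r_1<R/16$, put $\lambda=\tau_{r_1}$. Then $r_1\le\lambda^{-5m}$, and $\tau\le\phi'\le\lambda$ on $\cA$. By Proposition \ref{prop:A} or \ref{prop:B}, we can use Lemma \ref{lem:cut} on $\cA$ with $\Psi(|x|)=e^{\Phi(x)}$ and $A=C2^{\theta\tau}$. Condition \eqref{eq:start} holds by the choice of $\tau$. We obtain
\[
\|U\|_{2r}\le2^{(1+3\theta)\lambda}\|U\|_r\qquad\mbox{for }2r_1\le r\le R/4 .
\]
In particular \eqref{eq:inner} applies with $\rho=8r_1$, and it covers the radii $r\le2r_1$.

In both cases \eqref{eq:doubling} holds with $\mathcal K=4^{(1+7\theta)T}$. If $\ell\equiv1$, then $T=e^\theta\tau$ and $\mathcal K\le CN^{1+\varepsilon}$.
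\end{proof}

\begin{cor}[\textbf{SUCP and three spheres inequality}]\label{cor:sucp}
Let $P$ satisfy (A) or (B), and let $U\in H^{2m}(B_1)$ solve $PU=0$. If $U$ vanishes to infinite order at a point of $B_1$, then $U\equiv0$. Moreover, if $\ell\equiv1$ and $2r\le\rho\le R/2\le R_1/2$, then
\[
\int_{B_\rho}|U|^2\le\Big(C\int_{B_R}|U|^2\Big)^{1-\vartheta}\Big(\int_{B_r}|U|^2\Big)^{\vartheta},\qquad\vartheta=\frac1{1+(1+\varepsilon)\lceil\log_2(\rho/r)\rceil},
\]
with $C$ depending only on $n,m,M,\varepsilon$.
\end{cor}

\begin{proof}
If $U\not\equiv0$ in $B_{R/2}$, iteration of \eqref{eq:doubling} bounds $\|U\|_r$ from below by a multiple of a power of $r$. So infinite order vanishing at the origin forces $U=0$ in $B_{R/2}$. After an affine change of variables the same holds at every point of $B_1$, with a radius which is locally bounded from below. The first assertion follows by connectedness.

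For the second, we may assume $U\not\equiv0$ in $B_\rho$. Let $j=\lceil\log_2(\rho/r)\rceil$. Then $\|U\|_\rho^2\le(CN^{1+\varepsilon})^j\|U\|_r^2$, and it suffices to insert $N\le\|U\|_R^2/\|U\|_\rho^2$.
\end{proof}

\begin{rem}
For a homogeneous harmonic polynomial the doubling ratio equals $N$ at every radius. So the exponent $1+\varepsilon$ cannot be replaced by one smaller than $1$. To compare with \eqref{eq:olddoub}, note that $N_*$ is a product of seven consecutive doubling ratios, one of which is at most $N_*^{1/7}$. Theorem \ref{theo:doubling} therefore gives \eqref{eq:olddoub} with the exponent $(1+\varepsilon)/7$ instead of $8$, for $r\le R/2^8$ and $R\le R_1$. Unlike in \cite{MRSV}, here $R_1$ depends on $M$ and $\varepsilon$.
\end{rem}

\section{Optimality}\label{sec:opt}

Both constructions below join exponential solutions on a sequence of strips. This method is due to Cohen \cite{Co} and Pli\'s \cite{Pl}; see also \cite[Section 13.6]{Ho}. In this section $o(1)$ refers to the limit of large frequency, and constants are independent of the strip.

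\begin{theo}[\textbf{Necessity of \eqref{eq:osgood}}]\label{theo:modulus}
Let $m$ be odd and $h=(3m+1)/2$. Let $\omega$ be a modulus of continuity for which \eqref{eq:osgood} fails.
\begin{itemize}
\item[(i)] Let $Q$ be a homogeneous polynomial of degree $h$ which is not divisible by $\zeta\cdot\zeta$. There are a bounded function $a$ with $|a(x)-a(y)|\le C\omega(|x-y|)$, and a function $U\in C^\infty(\R^n)$, such that $\Delta^mU+aQ(\partial)U=0$, $0\in\operatorname{supp}U$, and $U$ vanishes on a half-space whose boundary contains $0$.
\item[(ii)] The same conclusion holds, with $U$ real, for some equation $\Delta^mU+\sum_{|\alpha|=h}a_\alpha\partial^\alpha U=0$ with real, bounded coefficients having modulus of continuity $C\omega$.
\end{itemize}
\end{theo}

\begin{proof}
Since $\zeta\cdot\zeta$ has no repeated factor, $Q$ does not vanish identically on $\{\zeta\cdot\zeta=0\}$. After an orthogonal change of variables, $Q_0=Q(1,i,0,\dots,0)\ne0$. Starting from a large $\tau_0$, define
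\[
s_k=\big(\tau_k\,\ell(\tau_k^{1/2})\big)^{-1/2},\qquad\tau_{k+1}=\tau_k+1/s_k .
\]
By \eqref{eq:ell}, $\tau_k^{-5/8}\le s_k\le\tau_k^{-1/2}$. Thus $\tau_k\to\infty$, $\tau_{k+1}\le2\tau_k$, and
\[
\sum_ks_k=\sum_ks_k^2(\tau_{k+1}-\tau_k)\le C\int_1^\infty\frac{d\tau}{\tau\,\ell(\tau^{1/2})}<\infty .
\]
Moreover,
\begin{equation}\label{eq:size}
s_k^{-m}\tau_k^{m-h}=s_k\,\ell(\tau_k^{1/2})^{\frac{m+1}2}\le s_k\,\ell(1/s_k)^{\frac{m+1}2}=\omega(s_k).
\end{equation}
Let $t_k=\sum_{j\ge k}s_j$ and $u_k=c_ke^{\tau_k(x_1+ix_2)}$. The constants $c_k>0$ are chosen so that $c_0=1$ and $|u_k|=|u_{k+1}|$ in the middle of the strip $S_k=\{t_{k+1}\le x_1\le t_k\}$.

Let $\chi$ be smooth and nondecreasing on $[0,1]$, equal to $0$ near $0$, to $1$ near $1$, and to $\sigma$ for $\frac1{10}\le\sigma\le\frac9{10}$. On $S_k$ we use the variables $\sigma=(x_1-t_{k+1})/s_k$, $\sigma'=x_2/s_k$, and we put
\[
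U=\chi(\sigma)u_k+(1-\chi(\sigma))u_{k+1}=u_kF,\qquad F=\chi(\sigma)+(1-\chi(\sigma))e^{\sigma-\frac12+i\sigma'}.
\]
We set $U=u_0$ for $x_1\ge t_0$ and $U=0$ for $x_1\le0$. Across $S_k$, in the direction of decreasing $x_1$, $\log|U|$ drops by at least $\tau_ks_k\ge\tau_k^{3/8}$. So all derivatives of $U$ tend to zero as $x_1\to0^+$, and $U\in C^\infty$.

Since $\tau_ks_k\to\infty$, on $S_k$ we have
\[
\Delta^mU=u_k(\tau_k/s_k)^mG_k,\qquad Q(\partial)U=u_k\tau_k^h(Q_0F+o(1)).
\]
Here $G_k$ is bounded, and $o(1)$ is small, in the $C^1$ norm with respect to $(\sigma,\sigma')$. Where $\chi$ is affine we have $\Delta^2U=0$. So $G_k$ vanishes near $\sigma=0$, near $\sigma=1$, and for $\frac1{10}\le\sigma\le\frac9{10}$. For $\sigma\le\frac15$ and for $\sigma\ge\frac45$ we have $|F|\ge\frac14$. There we define $a=-\Delta^mU/Q(\partial)U$, and we set $a=0$ elsewhere. By \eqref{eq:size},
\begin{equation}\label{eq:abound}
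|a|+s_k|\nabla a|\le C\omega(s_k)\quad\mbox{on }S_k,
\end{equation}
and $a=0$ on $\partial S_k$. By concavity, $\omega(s_k)\min\{1,d/s_k\}\le\omega(d)$ for all $d>0$. This proves (i).

For (ii), let $\partial_\pm=\frac12(\partial_1\pm i\partial_2)$ and consider $L=a\,\partial_-^h+\bar a\,\partial_+^h$, which has real coefficients. On $S_k$ the equation $\Delta^mU+LU=0$ reads
\[
a\,(F+o(1))+\bar a\,o(1)=-s_k^{-m}\tau_k^{m-h}G_k .
\]
For $\sigma\le\frac15$ and for $\sigma\ge\frac45$, this $\R$-linear equation has a unique solution $a$. Extended by zero, it again satisfies \eqref{eq:abound}. The required solution is $\operatorname{Re}U$.
\end{proof}

For $m=3$, part (i) also shows that the term $|D^3\Delta u|$ in \eqref{eq:new} is optimal. A homogeneous fifth order operator with constant coefficients can be given an arbitrary bounded coefficient if and only if it is a multiple of $\Delta$.

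The planar case of the next theorem goes back to Pli\'s \cite{Pl}. We give one proof for all dimensions.

\begin{theo}[\textbf{Smooth counterexamples}]\label{theo:smooth}
Let $h\le2m-1$. Assume that $h>(3m+3)/2$ if $n=2$, and that $h>(3m+1)/2$ if $n\ge3$. Then some operator \eqref{eq:model} with $C^\infty$ coefficients annihilates a function $U\in C^\infty(B_1)$ such that $U=0$ for $x_1\le0$ and $0\in\operatorname{supp}U$.
\end{theo}

\begin{proof}
Write $x=(t,x')$, $D_j=-i\partial_j$ and $\vartheta=1/(4m)$. For large $\tau$ set
\[
\begin{array}{llll}
l=4m,& P_0=\Delta^m+t^lD_2^h-D_2^{h-1},& \xi=\tau,&\mbox{if }n=2,\\[2pt]
l=1,& P_0=\Delta^m+tD_2^h-D_2^{h-1}D_3,& \xi=(\tau,\tau^{1-\vartheta},0,\dots,0),&\mbox{if }n\ge3 .
\end{array}
\]
In both cases $P_0$ acts on the functions $e^{i\xi\cdot x'}v(t)$ as
\begin{equation}\label{eq:odeop}
(\partial_t^2-|\xi|^2)^m+\tau^h(t^l-\tau^{-l\vartheta}).
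\end{equation}
The number $H=h-(l-1)\vartheta$ satisfies $(3m+2)/2\le H\le2m-1$. Hence $\theta=(H-2-2\vartheta)/(m-1)$ satisfies $\frac32+2\vartheta\le\theta<2$.

\emph{Step 1: approximate solutions.} Define positive functions $z$, $t_*$, $\kappa$ of $\tau$ by
\[
z^2=|\xi|^2+\tau^\theta,\qquad t_*^l=\tau^{-l\vartheta}(1-\tau^{\theta-2-\vartheta}),\qquad\kappa^2=\frac{l\,t_*^{l-1}\tau^h}{2mz\,\tau^{(m-1)\theta}} .
\]
Then $\tau^h(t_*^l-\tau^{-l\vartheta})=-\tau^{m\theta}$. As $\tau\to\infty$,
\[
z\sim\tau,\qquad z'\sim1,\qquad t_*\sim\tau^{-\vartheta},\qquad t_*'\sim-\vartheta\tau^{-1-\vartheta},\qquad\kappa^2\sim\tfrac l{2m}\tau^{1+2\vartheta}.
\]
Let $\sigma=\kappa(t-t_*)$ and $X=\partial_\sigma-\sigma$. For $v=e^{z(t-t_*)-\sigma^2/2}f(\sigma)$, the operator \eqref{eq:odeop} acts on $f$ as
\[
(\tau^\theta+2z\kappa X+\kappa^2X^2)^m+\tau^h\big((t_*+\sigma/\kappa)^l-\tau^{-l\vartheta}\big)=2mz\kappa\tau^{(m-1)\theta}(\partial_\sigma+\mathcal R).
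\]
Here the constant terms have cancelled, and the leading linear terms have combined into $X+\sigma=\partial_\sigma$. The remainder $\mathcal R$ is a polynomial of bounded degree in $\sigma$ and $\partial_\sigma$. Its coefficients are $O(\kappa\tau^{1-\theta}+\kappa/\tau+(\kappa t_*)^{-1})=O(\tau^{-\vartheta})$.

Let $J=[\tau^{\vartheta'}]$, with $0<\vartheta'<\vartheta/2$ to be chosen. Define $f_0=1$, $f_{j+1}=-\int_0^\sigma\mathcal Rf_j$, and $f=\sum_{j\le J}f_j$. Then $(\partial_\sigma+\mathcal R)f=\mathcal Rf_J$. All these polynomials have degree at most $CJ$. On such polynomials, in the norm $\sum_ia_i\sigma^i\mapsto\sum_i|a_i|J^i$, differentiation has norm at most $C$, while integration and multiplication by $\sigma$ have norm at most $J$. So the map $f_j\mapsto f_{j+1}$ has norm at most $C\tau^{-\vartheta}J^C\le\frac14$, if $\vartheta'$ is small and $\tau$ is large. Thus for $|\sigma|\le J$ we have $|f-1|\le\frac13$, and the function $u=e^{i\xi\cdot x'}v$ satisfies
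\begin{equation}\label{eq:quasi}
|\partial^\alpha u|\le C_\alpha\tau^{C_\alpha}|u|,\qquad|\partial^\alpha P_0u|\le C_\alpha\tau^{C_\alpha}4^{-J}|u| .
\end{equation}

\emph{Step 2: gluing.} An index $k$ denotes evaluation at $\tau=\tau_k$, and $t_k=t_*(\tau_k)$. Starting from a large $\tau_0$, define $\tau_{k+1}$ by
\[
t_{k+1}=t_k-s_k,\qquad s_k=J_k/(2\kappa_k).
\]
Since $s_k=o(t_k)$, this is possible, and $\tau_{k+1}/\tau_k=1+o(1)$. Also $\tau_k\to\infty$ and $t_k\to0$, since otherwise the $s_k$ would be bounded from below. Furthermore,
\[
\tau_{k+1}-\tau_k\ge1,\qquad|z_{k+1}-z_k|\,s_k\le Cs_k^2\tau_k^{1+\vartheta}=o(1).
\]
Let $u_k$ be the function of Step 1 multiplied by $c_k$, where $c_0=1$ and $c_{k+1}=c_ke^{-z_ks_k}$. Take a smooth function $\chi$ which vanishes near $0$ and equals $1$ on $[\frac14,1]$. On $S_k=\{t_{k+1}\le t\le t_k\}$ set
\[
U=\chi(\rho)u_k+\chi(1-\rho)u_{k+1},\qquad\rho=(t-t_{k+1})/s_k .
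\]
On $S_k$ both $u_k$ and $u_{k+1}$ satisfy \eqref{eq:quasi}, and $|u_{k+1}/u_k|$ is comparable to $e^{(\sigma_k^2-\sigma_{k+1}^2)/2}$. Hence $|u_k|\le Ce^{-cJ_k^2}|u_{k+1}|$ for $\rho\le\frac14$, and $|u_{k+1}|\le Ce^{-cJ_k^2}|u_k|$ for $\rho\ge\frac34$. With $V=|u_k|+|u_{k+1}|$ we obtain on $S_k$
\[
|\partial^\alpha U|\le C_\alpha\tau_k^{C_\alpha}V,\qquad|\partial^\alpha P_0U|\le C_\alpha\tau_k^{C_\alpha}4^{-J_k}V,\qquad|U|+|\partial_2U|\ge c\,\tau_k^{-1}V .
\]
For the last bound, apply $D_2-\tau_k$ and $D_2-\tau_{k+1}$ to $U$, which separates its two terms. It follows that all derivatives of
\[
b_0=-\frac{P_0U\;\overline U}{|U|^2+|\partial_2U|^2},\qquad b_1=-\frac{P_0U\;\overline{\partial_2U}}{|U|^2+|\partial_2U|^2}
\]
tend to zero as $t\to0^+$. The same is true of $U$, because $V\le Cc_k$ on $S_k$ and $z_ks_k\ge\tau_k^{1/4}$. We extend $U,b_0,b_1$ by zero for $t\le0$. They are smooth, and $P_0U+b_1\partial_2U+b_0U=0$ for $t<t_0$. A dilation completes the proof.
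\end{proof}

\begin{cor}[\textbf{The exact order}]\label{cor:class}
Let $n\ge2$, $m\ge3$ and $0\le h\le2m-1$. The following are equivalent.
\begin{itemize}
\item[(i)] Every operator \eqref{eq:model} with coefficients in $C^\infty(B_1)$ has the SUCP.
\item[(ii)] Every such operator has the WUCP.
\item[(iii)] Either $h\le(3m+1)/2$, or $n=2$ and $h\le(3m+3)/2$.
\end{itemize}
\end{cor}

\begin{proof}
Under (iii) the operator belongs, on every smaller ball and after a dilation, to class (A) with $\omega(s)=s$ or to class (B). So (i) follows from Corollary \ref{cor:sucp}. Clearly (i) implies (ii), and (ii) implies (iii) by Theorem \ref{theo:smooth}.
\end{proof}

\section{Appendix}

We use three standard facts of real algebraic geometry. For the first two see \cite[Chapters 2, 3, 6, 7]{vdD}, and for the third see \cite{Wo}. By a family we mean a semialgebraic family of sets depending on finitely many real parameters. Bounds are independent of the parameters.
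\begin{itemize}
\item[(S1)] The projections of a family form a family. For a family of subsets of $\R^2$, the boundary of each member lies in the zero set of a nonzero polynomial of bounded degree.
\item[(S2)] Let a member of a family of subsets of $\R\times\R^j$ project onto an interval $I$. Then it contains the graph of a map defined on $I$, and these maps can be chosen to form a family. For a family of real functions on intervals, the domain of each member splits, after removal of boundedly many points, into intervals on which the function is $C^1$ and monotone.
\item[(S3)] Let $V\subset\R^2$ be the zero set of a nonzero polynomial of degree $d$. For $\rho'\le\rho$, the $\rho'$-neighborhood of $V\cap B_\rho(x)$ has area at most $C(d)\rho\rho'$.
\end{itemize}
The argument is in the spirit of Yomdin's quantitative form of Sard's theorem \cite{Yo}.

\begin{proof}[Proof of Lemma \ref{lem:cover}]
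On $2\cD\times W$ we have $|\nabla_x\Pi|\le Cr\tau^h$. If $\kappa_k>\tau^{3/4}$, Lemma \ref{lem:euler} gives $\kappa_k\widetilde\Pi_k\ge c\tau^{m+3(m+1)/4}\ge c\tau^h$. So \eqref{eq:bad} is impossible for small $R_1$.

Let $\kappa_k\le\tau^{3/4}$. The set $E_k$ is the union of four sets, one for each choice of $\nu$ and $j$. Let $E$ be one of them. We regard as parameters the coefficients of $\Pi$, the numbers $\kappa_k$ and $r^{5m\delta}$, and the centers and radii defining $2\cD$ and $W$. Then the set of the points $(x,z,w)\in2\cD\times W$ satisfying \eqref{eq:bad} belongs to a family depending only on $m$. The same is true of its projection $E$.

Suppose that $E$ contains a segment $I$ parallel to the $x_j$ axis. By (S2) we can choose $(z(x),w(x))\in W$, for $x\in I$, so that \eqref{eq:bad} holds and the real and imaginary parts of
\[
z,\qquad w,\qquad f=\Pi(x,z(x),w(x))
\]
are $C^1$ and monotone on each of boundedly many subintervals. There $\partial_{x_j}\Pi=f'-z'\partial_z\Pi-w'\partial_w\Pi$. We divide by $\widetilde\Pi_k\ge\max\{1,|f|\}$ and use \eqref{eq:bad} and \eqref{eq:dw}. This gives
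\[
r^{5m\delta}\kappa_k\le\frac{|f'|}{\max\{1,|f|\}}+\frac{|z'|}{\kappa_k}+C(s^4+r^{1/3}2^{-k})\frac{|w'|}{\kappa_k}.
\]
By piecewise monotonicity, the definition of $W$ and the bound $|f|\le C\tau^{2m}$,
\[
\int_I\frac{|f'|}{\max\{1,|f|\}}\le C\log\tau,\qquad\int_I|z'|\le Cs^4\tau,\qquad\int_I|w'|\le Cs\tau .
\]
Since $\kappa_k\le s^4\tau$, $s\log\tau\le C$ and $\tau/\kappa_k^2=16r^{-\delta}4^{-k}$, we obtain
\[
|I|\le Cr^{-6m\delta}s\,4^{-k}(s^2+r^{1/3}2^{-k}).
\]
Now $s\le2^{-\gamma k}$, because $2^k\le\tau$, and $s\le Cr^{10m\delta}$ by \eqref{eq:sr}. Therefore
\[
|I|\le Cr^{4m\delta}s\,2^{-(2+\gamma)k}<\rho_k .
\]

It follows that every point of $E$ is at distance less than $\rho_k$ from $\partial E$. By (S1), $E_k$ lies in the $\rho_k$-neighborhood of the zero set $V$ of a nonzero polynomial of bounded degree. Let $Z_k$ be a maximal $\rho_k$-separated subset of $E_k$. The discs $B_{\rho_k}(y)$, $y\in Z_k$, cover $E_k$. For $\rho\ge\rho_k$, the discs $B_{\rho_k/2}(y)$ with $y\in Z_k\cap B_\rho(x)$ are disjoint and lie in the $2\rho_k$-neighborhood of $V\cap B_{2\rho}(x)$. Comparing areas by means of (S3), we get \eqref{eq:count}.
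\end{proof}

\end{document}
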